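# Exact and asymptotically efficient inference in the presence of nuisance parameters using a leave-out Stein identity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Efficient tests of composite hypotheses usually attain their nominal level only in the limit. Outside models with special structure, the available finite-sample procedures are conservative or lose power. We show that exactness and first-order efficiency are compatible in great generality. For every parameter with a bounded unbiased estimator, we construct a randomized p-value that is exactly uniform under every distribution and at every sample size, and that is asymptotically equivalent to the Wald p-value. This gives efficient confidence intervals with constant coverage and an exact, efficient solution of the nonparametric Behrens–Fisher problem. For an arbitrary null hypothesis on independent and identically distributed data, we give a necessary and sufficient condition for a one-sided asymptotically normal test to have an exact equivalent. The condition is also sufficient for chi-square tests. It holds for all smooth algebraic hypotheses in continuous and lattice exponential families.

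**keywords:** similar tests, nuisance parameters, U-statistics, Stein's method, Behrens–Fisher problem

## 1 Introduction

A test is called *similar* at level $\alpha$ if it rejects with probability exactly $\alpha$ under every distribution in the null hypothesis [11]. Similar tests correspond to confidence sets whose coverage does not depend on nuisance parameters. Finding powerful ones is a problem as old as the Neyman–Pearson theory. The classical solutions use conditioning on a sufficient statistic, invariance [8], or a device tailored to one model, such as Scheffé's test for two normal means [13]. When none of these applies, a basic question has to our knowledge remained open: when can a test be both similar in finite samples and asymptotically efficient? This paper answers that question.

**Example 1.** Independent samples are drawn from arbitrary distributions $P_1$ and $P_2$ on $\mathbb R$. The nonparametric Behrens–Fisher problem asks for inference on
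$$\tau=\mathsf P(X<Y)+\tfrac12\mathsf P(X=Y),\qquad X\sim P_1,\ Y\sim P_2 .$$
The Brunner–Munzel test of $\tau=\frac12$ is asymptotically valid [4]. The studentized permutation test is in addition exact when $P_1=P_2$ [5]. Neither is exact on the whole null hypothesis. We obtain an interval that covers $\tau$ with probability exactly $1-\alpha$ for all $P_1$ and $P_2$, and whose endpoints agree to first order with the Wald endpoints.

For exponential families, Wijsman [17] constructed similar tests of polynomial hypotheses by applying differential operators to compactly supported functions. Linnik [9] developed an analytic theory of such tests. He also showed that in the normal Behrens–Fisher problem they cannot satisfy certain natural regularity conditions. McCormack [10] studied the existence of unbiased tests in multinomial models. These existence results do not give efficient tests.

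In nonparametric models, Schlag [14] obtained exact tests by randomly reducing the data to binary variables, which in general discards information. Romano and Wolf [12] and Austern and Mackey [1] constructed efficient intervals for a bounded mean with coverage *at least* $1-\alpha$. Recently, Zhu and Duchi [18] used a leave-one-out duality to obtain finite-sample valid, asymptotically optimal tests for a mean. Those guarantees are inequalities, so an approximation error can be absorbed in a safety margin. Similarity imposes one equation for each null distribution and leaves no such margin.

Our construction satisfies all of these equations identically. If a function of a few observations has mean zero, so does its product with any bounded function of the other observations. Hoeffding [7] showed that, under linear moment restrictions, sums of such products exhaust the symmetric unbiased estimators of zero. We show that for large samples the average of these products acts, uniformly over all data sets, as the Gaussian operator of Stein [15]. Solving Stein's equation then produces an exact test close to the optimal test of the limiting Gaussian experiment.

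This approach has three consequences. First, every parameter with a bounded unbiased estimator has an exact and efficient confidence distribution. Second, we can characterize the one-sided asymptotic tests that can be made exact. Third, smooth algebraic hypotheses in exponential families admit efficient similar tests, whereas some real-analytic hypotheses admit only trivial ones.

Section 2 introduces leave-out statistics and their expansion. Section 3 constructs the confidence intervals. Section 4 treats general hypotheses and exponential families, and Section 5 discusses limitations. All proofs are in the supplementary text that follows the references.

## 2 Leave-out statistics

### 2.1 Setting

We observe $r$ independent samples. Sample $a$ consists of $n_a$ independent and identically distributed (iid) observations $X_{a,i}$ with law $P_a$. Write $P=(P_1,\dots,P_r)$ and $n=\sum_a n_a$.

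**Assumption 1.** There is a fixed $\kappa>0$ such that $n_a\ge\kappa n$ for all $a$.

A *kernel* is a bounded measurable function $\psi$, with values in $\mathbb R^q$, of $k$ observations from each sample. We take it to be symmetric within each sample. Its mean and its influence functions are
$$\tau(P)=\mathbb E_P\psi,\qquad \psi^P_a(x)=k\{\mathbb E_P(\psi\mid X_{a,1}=x)-\tau(P)\}.$$
Examples of $\tau(P)$ include the parameter in Example 1, Kendall's and Spearman's correlations, and the moments and cumulants of bounded variables. Any polynomial in such parameters is again of this form.

A *block* $S$ is a choice of $k$ indices from each sample, and $\psi_S$ is the value of the kernel on that block. The U-statistic is the average $U=\operatorname{ave}_S\psi_S$. Let $h_{a,i}$ be the average of $\psi_S$ over the blocks containing observation $(a,i)$. Define
$$\hat\Sigma=k^2\sum_a\frac{n}{n_a^2}\sum_i(h_{a,i}-U)(h_{a,i}-U)^\top,\qquad 
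\Sigma_n(P)=\sum_a\frac n{n_a}\,\mathbb E_P\,\psi_a^P\psi_a^{P\top}.$$
We write $U_{-S}$ and $\hat\Sigma_{-S}$ for the statistics computed after deleting block $S$. When all $n_a\ge4k$, these covariance matrices lie in a fixed set $\mathbb S=\{\Sigma\succeq0:\|\Sigma\|\le C_0\}$.

### 2.2 An exact identity and its Gaussian limit

**Definition 1 (Leave-out statistic).** For bounded measurable $G:\mathbb R^q\times\mathbb S\to\mathbb R^q$ and $m\in\mathbb R^q$, let
$$L_nG(m)=\sqrt n\,\operatorname{ave}_S\big\langle\psi_S-m,\ G\big(\sqrt n(U_{-S}-m),\hat\Sigma_{-S}\big)\big\rangle .$$

Since $\psi_S$ is independent of the observations outside $S$, we have for every $P$
$$\mathbb E_P\,L_nG(m)=\sqrt n\,\big\langle\tau(P)-m,\ \mathbb E_P\,G\big(\sqrt n(U_{-S}-m),\hat\Sigma_{-S}\big)\big\rangle. \tag{1}$$
Thus $\alpha+L_nG(m)$ is a similar test of $\tau(P)=m$, provided that it takes values in $[0,1]$. The next result lets us control its values.

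Write $H(z,\Sigma)=\langle z,G(z,\Sigma)\rangle$. We call $G$ *admissible* if $G$, $H$ and their derivatives up to order three are bounded and continuous. Define
$$\mathcal AG(z,\Sigma)=H(z,\Sigma)-\sum_{i,j}\Sigma_{ij}\,\partial_{z_j}G_i(z,\Sigma).$$

**Proposition 1.** Suppose that Assumption 1 holds, all $n_a\ge4k$, and $G$ is admissible. For every data set there is a function $R$ such that, for every $m$ and with $z=\sqrt n(U-m)$,
$$L_nG(m)=\mathcal AG(z,\hat\Sigma)+R(z),\qquad |R(z)|\le Cn^{-1/2}.$$
Suppose also that $q=1$ and that $H_{zz},H_{z\Sigma},G_{zz},G_{zzz},G_{z\Sigma}$ are all $O((1+|z|)^{-3})$. Then
$$|R'(z)|\le Cn^{-1/2}(1+|z|)^{-3}.$$
The constant $C$ does not depend on the data or on $n$.

## 3 Exact confidence intervals for parameters with bounded unbiased estimators

In this section $q=1$. Let $\Phi$ be the standard normal distribution function, and let $\gamma(f)$ be the standard normal mean of $f$. Stein's equation $wg(w)-g'(w)=f(w)-\gamma(f)$ is solved by
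$$g_f(w)=e^{w^2/2}\int_w^\infty\{f(u)-\gamma(f)\}e^{-u^2/2}\,du .$$
Fix a smooth nondecreasing function $F$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$.

> **Algorithm 1.** Exact p-value for $\tau(P)\le m$
>
> **Input:** the data, a kernel, an integer $J\ge2$, and an independent $\xi\sim\mathrm{Unif}(0,1)$.
>
> 1. For $1\le j<J$, let $f_j(w)=F(J(w-c_j))$, with $c_j$ chosen so that $\gamma(f_j)=j/J$.
> 2. Let $g_j(w)=(1-1/J)\,g_{f_j}(w)+(4J^2)^{-1}(4+w^2)^{-1/2}$.
> 3. Let $G_j(z,\Sigma)=\sigma^{-1}g_j(z/\sigma)$, where $\sigma=(\Sigma+1/J)^{1/2}$.
> 4. Let $\varphi_j(m)=j/J+L_nG_j(m)$. Put $\varphi_0=0$ and $\varphi_J=1$.
> 5. Let $\varphi(\cdot,m)$ be the linear interpolation of the points $(j/J,\varphi_j(m))$.
>
> **Output:** the solution $\pi_n(m)$ of $\varphi(\pi_n(m),m)=\xi$.

Section S2 gives a threshold $n(J)$, free of $P$, beyond which $\varphi(\alpha,m)$ is increasing in $\alpha$ and decreasing in $m$ for every data set. We use the largest $J=J_n\le n$ such that $n\ge n(J)$, so $J_n\to\infty$. If there is no such $J$, we set $\pi_n\equiv\xi$.

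**Proposition 2 (Exact and efficient pivot).** Under Assumption 1, the following hold for every real-valued kernel.

(a) The function $m\mapsto\pi_n(m)$ is continuous and nondecreasing.

(b) For every $P$ and every $n$, the variable $\pi_n(\tau(P))$ is uniform on $(0,1)$. Whenever $J_n$ is defined and $0<\alpha<1$, the difference $\mathsf P\{\pi_n(m)\le\alpha\}-\alpha$ has the sign of $\tau(P)-m$.

(c) For each $\sigma_0>0$, uniformly over $P$ with $\Sigma_n(P)\ge\sigma_0$,
$$\sup_m\Big|\pi_n(m)-\Phi\big(\sqrt n\,(m-U)/\hat\Sigma^{1/2}\big)\Big|\to0\quad\text{in probability.}$$

**Corollary 1.** The set $\{m:\alpha/2<\pi_n(m)\le1-\alpha/2\}$ is an interval with coverage exactly $1-\alpha$ for every $P$ and $n$. The estimator $\hat\tau=\sup\{m:\pi_n(m)\le\frac12\}$, truncated to $[\inf\psi,\sup\psi]$, has $\tau(P)$ as a median for every $P$ and $n$. Under the condition in (c), $\hat\tau=U+o_p(n^{-1/2})$, and the endpoints of the interval are
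$$U\pm\Phi^{-1}(1-\alpha/2)\,(\hat\Sigma/n)^{1/2}+o_p(n^{-1/2}).$$

The U-statistic is asymptotically efficient in the unrestricted model [16], so exactness costs nothing to first order. Taking $r=2$ and $k=1$ solves the problem of Example 1. Randomization is unavoidable because the model contains point masses. Boundedness cannot simply be dropped either, because no nontrivial valid test exists for an unrestricted mean [2].

## 4 Exact tests for general composite hypotheses

### 4.1 A necessary and sufficient condition

We now take a single iid sample, an arbitrary null hypothesis $\mathcal P_0$, and $\alpha\in(0,1)$. Write $\Delta_ns=n^{-1/2}\sum_is(X_i)$. We start from tests $\varphi_n^*$ that are valid only asymptotically.

**Assumption 2.** For each $P\in\mathcal P_0$ there is an $\mathbb R^q$-valued function $s_P$, with mean zero and identity covariance under $P$, such that $\varphi^*_n-f(\Delta_ns_P)\to0$ in probability under $P$. Here $f$ is one of

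- the *one-sided* test $\mathbf 1\{z>\Phi^{-1}(1-\alpha)\}$, with $q=1$;
- the *chi-square* test $\mathbf 1\{|z|^2>\chi^2_{q,1-\alpha}\}$.

In regular models, the score, Wald and likelihood ratio tests have this form, with $s_P$ the standardized efficient score [16].

**Definition 2.** A *null kernel* is a real-valued kernel, of any order $k$, with mean zero under every $P\in\mathcal P_0$. For a family $\Psi$ of null kernels, $\mathcal I_P(\Psi)$ is the closed linear span of their influence functions in $L^2(P)$.

**Definition 3.** An *exact version* of $(\varphi_n^*)$ is a sequence of tests $\varphi_n$ such that, for every $P\in\mathcal P_0$, we have $\mathbb E_P\varphi_n=\alpha$ for all $n$ and $\mathbb E_P|\varphi_n-\varphi_n^*|\to0$.

An exact version has the same limiting power as $\varphi_n^*$ against every sequence of alternatives contiguous to a null distribution. It therefore inherits any local asymptotic optimality of $\varphi_n^*$.

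**Proposition 3.** Suppose that Assumption 2 holds. An exact version exists if there is a countable family $\Psi$ of null kernels such that, for every $P\in\mathcal P_0$, the components of $s_P$ belong to $\mathcal I_P(\Psi)$. In the one-sided case, this condition is also necessary.

No smoothness or finite-dimensionality is required of $\mathcal P_0$.

### 4.2 Application to exponential families

Let $dP_\theta=\exp\{\theta^\top T-A(\theta)\}\,d\nu$ on a standard Borel space, with $\theta$ in an open subset of $\mathbb R^d$.

**Assumption 3.** One of the following holds.

(C) Some convolution power of the law of $T$ has a nonzero absolutely continuous part, and $p_1,\dots,p_l$ are polynomials in $\theta$.

(L) The statistic $T$ takes values in $\mathbb Z^d$, the differences of its support points generate $\mathbb Z^d$, and $p_1,\dots,p_l$ are polynomials in $(e^{\theta_1},\dots,e^{\theta_d})$.

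**Proposition 4.** Suppose that Assumption 3 holds. Let $\mathcal P_0=\{P_\theta:\theta\in\Theta_0\}$, where $\Theta_0$ is a submanifold on which all $p_i$ vanish. Suppose that its tangent space at each $\theta$ is $\{v:v^\top\nabla p_i(\theta)=0\text{ for all }i\}$. Then every sequence of tests satisfying Assumption 2, with $s_P$ orthogonal to the scores of the null model, has an exact version.

Efficient scores satisfy this orthogonality by definition. The alternative may be the full family, a curved subfamily, or a regular model outside the family.

Gaussian means and covariances are rational functions of $\theta$, and multinomial probabilities are rational functions of $e^\theta$. Proposition 4 therefore covers polynomial constraints on these quantities wherever their Jacobian has full rank. Examples are equal correlations, equal coefficients of variation, vanishing tetrads and marginal homogeneity.

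Real-analyticity of the null hypothesis is not enough.

**Proposition 5.** Let $X_i\sim\mathcal N(\theta,I_2)$, fix $c>0$, and consider the hypothesis $\theta_2=\theta_1^c$, $\theta_1>0$. If $c$ is rational, the Wald test has an exact version. If $c$ is irrational, every similar test has power identically equal to $\alpha$, at every sample size.

## 5 Discussion

We showed that the possibility of exact and efficient inference is governed by the bounded unbiased estimators of zero. Their own efficiency is irrelevant. What matters is the span of their influence functions.

The exactness statements hold at every sample size, but the efficiency statements are asymptotic. In Propositions 3 and 4 they are local, and pointwise in the nuisance parameter. We have not optimized the thresholds $n(J)$ or studied small-sample power. The second-order cost of similarity, and the necessity of our condition for chi-square tests, are left open.

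---

# Supplementary text

## S1 Proof of Proposition 1

The $O(\cdot)$ bounds in this section are uniform over data sets. Put $d_S=\psi_S-U$ and $e_S=U_{-S}-U$. Both average to zero over $S$, by symmetry.

**Stability.** A fraction $O(1/n)$ of all blocks meets a given block $S$. The same is true among the blocks containing a given observation outside $S$. Deleting $S$ therefore changes $U$, and each retained $h_{a,i}$, by $O(1/n)$. It also changes $n/n_a$ by $O(1/n)$ and removes $k$ terms from each empirical covariance. Hence
$$e_S=O(1/n),\qquad \hat\Sigma_{-S}-\hat\Sigma=O(1/n). \tag{2}$$

**Covariance identity.** Let $W_0$ be the average of $\psi_S\psi_{S'}^\top$ over disjoint pairs of blocks. Let $W_a$ be its average over pairs that share exactly one observation, belonging to sample $a$. Then
$$\operatorname{ave}_Sd_Se_S^\top=W_0-UU^\top .$$
Two independent uniform blocks are of the type counted in $W_a$ with probability $k^2/n_a+O(n^{-2})$. They share two or more observations with probability $O(n^{-2})$. Thus
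$$UU^\top-W_0=\sum_a\frac{k^2}{n_a}(W_a-W_0)+O(n^{-2}).$$
In particular $W_0=UU^\top+O(1/n)$.

Two independent uniform blocks through a given observation share another one with probability $O(1/n)$. Therefore $n_a^{-1}\sum_ih_{a,i}h_{a,i}^\top=W_a+O(1/n)$. Since $n_a^{-1}\sum_ih_{a,i}=U$, we obtain
$$\hat\Sigma=k^2\sum_a\frac n{n_a}(W_a-W_0)+O(1/n)=-n\operatorname{ave}_Sd_Se_S^\top+O(1/n). \tag{3}$$

We record two probabilistic bounds for later use. The matrices $W_a$ and $W_0$ are bounded U-statistics, so their entries have variance $O(1/n)$. Moreover $k^2\,\mathbb E(W_a-W_0)=\mathbb E\,\psi_a^P\psi_a^{P\top}$. Together with (3) and Hoeffding's projection [6; 16, Chapter 12], this gives, uniformly in $P$,
$$\mathbb E\|\hat\Sigma-\Sigma_n(P)\|^2\le\frac Cn,\qquad 
\mathbb E\Big|U-\tau(P)-\sum_a\frac1{n_a}\sum_i\psi_a^P(X_{a,i})\Big|^2\le\frac C{n^2}. \tag{4}$$

**Expansion.** Let $\delta_S=\sqrt n\,e_S=O(n^{-1/2})$, which does not depend on $m$. Then
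$$\sqrt n(U_{-S}-m)=z+\delta_S,\qquad \sqrt n(\psi_S-m)=(z+\delta_S)+\sqrt n(d_S-e_S).$$
Because $d_S-e_S$ averages to zero,
$$L_nG(m)=\operatorname{ave}_SH(z+\delta_S,\hat\Sigma_{-S})+\sqrt n\operatorname{ave}_S\big\langle d_S-e_S,\ G(z+\delta_S,\hat\Sigma_{-S})-G(z,\hat\Sigma)\big\rangle .$$
Write the difference of the two values of $G$ as $D_zG(z,\hat\Sigma)\delta_S+\rho_S(z)$. By (2) and Taylor's theorem, $\rho_S=O(1/n)$. By (2) and (3), the matrix
$$E=\hat\Sigma+n\operatorname{ave}_S(d_S-e_S)e_S^\top$$
is $O(1/n)$. The remainder is therefore
$$R(z)=\operatorname{ave}_S\{H(z+\delta_S,\hat\Sigma_{-S})-H(z,\hat\Sigma)\}+\sum_{i,j}E_{ij}\partial_{z_j}G_i(z,\hat\Sigma)+\sqrt n\operatorname{ave}_S\langle d_S-e_S,\rho_S(z)\rangle ,$$
and each of its three terms is $O(n^{-1/2})$.

For $q=1$, differentiate these terms in $z$. The derivatives are bounded respectively by constant multiples of
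$$n^{-1/2}\sup(|H_{zz}|+|H_{z\Sigma}|),\qquad n^{-1}\sup|G_{zz}|,\qquad n^{-1/2}\sup(|G_{zzz}|+|G_{z\Sigma}|).$$
The suprema are over $\Sigma\in\mathbb S$ and points within a bounded distance of $z$. This proves the second claim. ∎

## S2 Proofs of Proposition 2 and Corollary 1

**Properties of the Stein solution.** Let $M(w)=\int_0^\infty e^{-wu-u^2/2}du$. Integration by parts gives $wM(w)=1+M'(w)$. Thus $wM(w)$ is less than $1$ and is increasing on $\mathbb R$. Also $|M^{(i)}(w)|\le i!\,w^{-i-1}$ for $w>0$.

Define $Kf(w)=\gamma(f)+wg_f(w)$. A change of variables gives
$$Kf(w)=\{1-|w|M(|w|)\}\gamma(f)+|w|\int_0^\infty f\big(w+u\operatorname{sign}w\big)e^{-|w|u-u^2/2}du .$$
So $Kf(w)$ is the mean of $f$ under a probability measure depending only on $w$. In particular $K$ preserves order and constants.

For $f=\mathbf 1_{(c,\infty)}$, we have
$$g_f(w)=\Phi(c)M(w)\quad(w\ge c),\qquad g_f(w)=\{1-\Phi(c)\}M(-w)\quad(w\le c).$$
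Hence $g_f>0$ and $Kf$ is increasing. Each $f_j$ is a mixture of such indicators, with $c$ in a compact set. So $g_{f_j}$ is smooth and positive, it equals a multiple of $M(|w|)$ in each tail, and $Kf_j$ is increasing.

**Admissibility.** The bounds on $M$, and direct differentiation of $(4+w^2)^{-1/2}$, give
$$g_j^{(i)}(w)=O((1+|w|)^{-1-i})\quad(i\ge0),\qquad (wg_j)^{(i)}=O((1+|w|)^{-2-i})\quad(i\ge1).$$
Put $w=z/\sigma$. For fixed $J$, the scale $\sigma$ is bounded above and away from zero. We have
$$H=wg_j(w),\qquad \partial_\sigma H=-\sigma^{-1}w\,(wg_j)',\qquad \partial_\sigma G_j=-\sigma^{-2}(wg_j)'.$$
The operator $w\partial_w$ preserves the bounds above. Hence $G_j$ is admissible and satisfies the five decay conditions of Proposition 1.

**Monotonicity.** Let $\lambda=\hat\Sigma/(\hat\Sigma+1/J)\in[0,1)$. At $\Sigma=\hat\Sigma$ we have $\mathcal AG_j=wg_j-\lambda g_j'$. Stein's equation and Proposition 1 give, for $1\le j<J$,
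$$\varphi_j=\frac j{J^2}+\Big(1-\frac1J\Big)\{\lambda f_j(w)+(1-\lambda)Kf_j(w)\}+\frac{b(w)}{4J^2}+R_j(z), \tag{5}$$
where $b(w)=w(4+w^2)^{-1/2}+\lambda w(4+w^2)^{-3/2}$. Direct calculation shows that
$$|b|\le2,\qquad b'(w)\ge2(4+w^2)^{-3/2}.$$
The expression in braces in (5) lies in $[0,1]$. It is nondecreasing in $w$, and it is nondecreasing in $j$ because $f_j\le f_{j+1}$.

Without the remainders, consecutive members of $\varphi_0,\dots,\varphi_J$ therefore differ by at least $1/(2J^2)$. The $z$-derivatives of $\varphi_1,\dots,\varphi_{J-1}$, again without the remainders, are at least $\beta_J(1+|z|)^{-3}$ for some $\beta_J>0$ free of the data. By Proposition 1, we can choose $n(J)$ so that for $n\ge n(J)$ all $n_a\ge4k$ and
$$|R_j|\le\frac1{8J^2},\qquad |R_j'(z)|\le\frac{\beta_J}2(1+|z|)^{-3}.$$
Then $0<\varphi_1<\dots<\varphi_{J-1}<1$, and each of these functions is continuous and strictly decreasing in $m$. So $\pi_n$ is well defined and (a) holds.

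**Exactness.** The event $\pi_n(m)\le\alpha$ is the event $\xi\le\varphi(\alpha,m)$, and so has probability $\mathbb E_P\varphi(\alpha,m)$. By (1) and $G_j>0$, this equals $\alpha$ plus a positive multiple of $\tau(P)-m$. This proves (b). When $\pi_n\equiv\xi$, both (a) and (b) are immediate.

**Efficiency.** Put $\delta=2/J+1-\lambda$. By (5), $|\varphi_j-f_j(w)|\le\delta$. Also $|c_j-\Phi^{-1}(1-j/J)|\le1/J$.

Let $u=1-\Phi(w)$. Since $\Phi$ is $\frac12$-Lipschitz, $f_j(w)=1$ when $j/J\ge u+1/J$, and $f_j(w)=0$ when $j/J\le u-1/J$. On the event $\delta<\xi<1-\delta$, it follows that $|\pi_n(m)-u|\le2/J$ for all $m$.

If $\Sigma_n(P)\ge\sigma_0$, then (4) and $J_n\to\infty$ imply that $\lambda\to1$ in probability, uniformly in $P$. Hence the event above has probability tending to one. Finally $u=\Phi(\lambda^{1/2}\sqrt n(m-U)/\hat\Sigma^{1/2})$, which proves (c). ∎

For Corollary 1, part (a) shows that the set is an interval, and part (b) gives its coverage. The events $\pi_n(\tau(P))\le\frac12$ and $\pi_n(\tau(P))>\frac12$ each have probability $\frac12$. They imply $\hat\tau\ge\tau(P)$ and $\hat\tau\le\tau(P)$, respectively. The expansions follow by inverting (c). ∎

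## S3 Proof of Proposition 3

For a kernel $\psi$ of order $k$ and a mean-zero $v\in L^2(P)$, we have
$$\langle\psi^P,v\rangle_{L^2(P)}=\mathbb E_P\Big[\psi\sum_{i\le k}v(X_i)\Big]. \tag{6}$$
The right side is unchanged when a nonsymmetric $\psi$ is symmetrized.

**Necessity.** Let $(\varphi_n)$ be an exact version in the one-sided case. The symmetrization $\psi_n$ of $n^{-1/2}(\varphi_n-\alpha)$ is a null kernel. By (6), the central limit theorem and uniform integrability,
$$\langle\psi_n^P,v\rangle=\mathbb E_P[(\varphi_n-\alpha)\Delta_nv]\longrightarrow\Phi'\big(\Phi^{-1}(1-\alpha)\big)\,\langle s_P,v\rangle .$$
Closed subspaces are weakly closed, so $s_P\in\mathcal I_P(\{\psi_n\})$ for every $P\in\mathcal P_0$.

**Sufficiency.** We build countably many sequences of similar tests. We then select one using a small pilot sample, as is customary in adaptive estimation [3].

*Step 1: smooth targets.* For each $\eta\in\{\frac12,\frac13,\dots\}$, choose a smooth function $f_\eta$ with values in a compact subinterval of $(0,1)$, such that $\gamma(f_\eta)=\alpha$ and $\gamma(|f_\eta-f|)\le\eta$. To do so, smooth the jump of $f$ on a short interval, shift the jump to restore the mean, and mix with the constant $\alpha$.

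There is a smooth vector field $g$ satisfying
$$\langle w,g\rangle-\operatorname{div}g=f_\eta-\alpha,\qquad |D^ig(w)|\le C_i(1+|w|)^{-1-i}. \tag{7}$$
In the one-sided case, take $g=g_{f_\eta}$ and use Section S2. In the chi-square case, write $f_\eta(w)-\alpha=a(|w|)$ and take $g(w)=\omega(|w|)\,w$, where
$$\omega(t)=t^{-q}e^{t^2/2}\int_t^\infty a(u)u^{q-1}e^{-u^2/2}du .$$
Differentiation verifies the equation in (7). The integral over $(0,\infty)$ vanishes, and $a$ is constant near $0$ and near $\infty$. For small and large $t$, respectively, we therefore have
$$\omega(t)=-a(0)e^{t^2/2}\int_0^1y^{q-1}e^{-t^2y^2/2}dy,\qquad 
\omega(t)=\frac{a(\infty)}{t^2}\int_0^\infty\Big(1+\frac{2y}{t^2}\Big)^{q/2-1}e^{-y}dy .$$
These formulas give smoothness at the origin and the bounds in (7).

*Step 2: candidate tests.* Let $\chi$ be a smooth $[0,1]$-valued function, equal to $1$ when $\|\Sigma-I\|\le\frac14$ and to $0$ when $\|\Sigma-I\|\ge\frac12$. Put
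$$G(z,\Sigma)=\chi(\Sigma)\,\Sigma^{-1/2}g(\Sigma^{-1/2}z).$$
Derivatives in $\Sigma$ act on $g$ through the operators $w_i\partial_{w_j}$, which preserve the bounds in (7). So $G$ is admissible. Moreover
$$\alpha+\mathcal AG(z,\Sigma)=\{1-\chi(\Sigma)\}\alpha+\chi(\Sigma)f_\eta(\Sigma^{-1/2}z). \tag{8}$$
This function is Lipschitz and bounded away from $0$ and $1$.

Averaging a kernel over the subsets of a larger block does not change its influence function, so kernels of different orders can be combined. Enumerate by $j$ all pairs $(\eta,\psi)$, where $\psi$ is a $q$-vector of finite rational combinations of members of $\Psi$. Let $\psi_j$ and $G_j$ be the corresponding kernel and field, and let $F_j$ be the function (8).

By Proposition 1, $\alpha+L_nG_j(0)$ lies in $[0,1]$ for all data sets once $n$ exceeds a threshold depending only on $j$. Let $\varphi_n^{(j)}$ be this statistic above the threshold, and the constant $\alpha$ below it. By (1), every $\varphi_n^{(j)}$ is similar.

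*Step 3: distance from the target.* Fix $P\in\mathcal P_0$. Let $(Y_j,W)$ be centered Gaussian with the covariance of $(\psi_j^P,s_P)$, and let $\Sigma_j=\operatorname{Var}Y_j$. Define
$$D_{j,n}=\mathbb E_P|\varphi_n^{(j)}-\varphi_n^*|,\qquad D_j=\mathbb E|F_j(Y_j,\Sigma_j)-f(W)| .$$
For fixed $\eta$, the hypothesis lets us take $\psi_j^P$ arbitrarily close to $s_P$. Then $\mathbb E|Y_j-W|^2$ and $\Sigma_j-I$ are arbitrarily small. By (8), $\inf_jD_j=0$.

We claim that there are constants $B_j$, free of $P$, with the following property. For each $P$ and $\epsilon>0$ there are $K_0$ and $n_0$ such that
$$|D_{j,n}-D_j|\le\epsilon+K_0B_jn^{-1/6}\qquad\text{for all }j\text{ and all }n\ge n_0. \tag{9}$$

To prove this, approximate $f$ in $L^1(\gamma)$ by a bounded Lipschitz $\tilde f$. Then approximate $s_P$ in $L^2(P)$ by a bounded mean-zero $\tilde s$. Let $\tilde W$ be the Gaussian vector corresponding to $\tilde s$, defined jointly with $(Y_j,W)$. By Assumption 2 and the central limit theorem, we can arrange that for large $n$
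$$\mathbb E_P|\varphi^*_n-\tilde f(\Delta_n\tilde s)|\le\epsilon/2,\qquad \mathbb E|f(W)-\tilde f(\tilde W)|\le\epsilon/2 .$$
These choices do not involve $j$.

By Proposition 1 and (4), $\mathbb E_P|\varphi_n^{(j)}-F_j(\Delta_n\psi_j^P,\Sigma_j)|$ is at most $n^{-1/2}$ times a constant depending only on $j$. It remains to compare the means of $|F_j(y,\Sigma_j)-\tilde f(w)|$ under $(\Delta_n\psi_j^P,\Delta_n\tilde s)$ and under $(Y_j,\tilde W)$.

Consider any $\Lambda$-Lipschitz function of a normalized sum of iid centered vectors bounded by $B$. Smoothing at scale $h$ and applying Lindeberg's replacement bounds the error of the Gaussian approximation by $C_q\Lambda(h+B^3h^{-2}n^{-1/2})$. Taking $h=Bn^{-1/6}$ gives $2C_q\Lambda Bn^{-1/6}$. In our case, each of $\Lambda$ and $B$ is at most a constant depending on $j$ times a constant depending on $(P,\epsilon)$. This proves (9).

*Step 4: selection.* Let $\ell=\lfloor n^{1/4}\rfloor$ and $n'=n-\ell^2$. Choose integers $N_\ell\to\infty$ such that, for large $\ell$,
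$$N_\ell\le\ell^{1/4},\qquad \max_{j\le N_\ell}B_j\le\ell^{1/12}.$$
Split the first $\ell^2$ observations into $\ell$ groups of size $\ell$. Let $\hat D_j$ be the average of $|\varphi_\ell^{(j)}-\varphi_\ell^*|$ over these groups, and let $\hat\jmath$ be the smallest minimizer of $\hat D_j$ over $j\le N_\ell$. Let $\varphi_n$ be the test $\varphi_{n'}^{(\hat\jmath)}$ applied to the remaining observations. For the finitely many $n$ at which this is undefined, take $\varphi_n=\alpha$. Conditioning on the pilot sample shows that $\varphi_n$ is similar.

We have $\mathbb E\max_{j\le N_\ell}|\hat D_j-D_{j,\ell}|\le N_\ell\,\ell^{-1/2}\to0$. By (9), both $D_{j,\ell}-D_j$ and $D_{j,n'}-D_j$ tend to zero uniformly over $j\le N_\ell$. Hence
$$\mathbb E\,D_{\hat\jmath,n'}\le\min_{j\le N_\ell}D_j+o(1)\longrightarrow0 .$$
So $\varphi_n$ is asymptotically equivalent to $\varphi^*_{n'}$ applied to the remaining observations. That test is equivalent to $\varphi_n^*$, because deleting $o(n)$ observations changes $\Delta_ns_P$ by $o_p(1)$ and $f$ is continuous almost everywhere. ∎

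## S4 Proofs of Propositions 4 and 5

Write $T_N=\sum_{i\le N}T(X_i)$. Fix a parameter value $\theta^0$, and let $Q$ be the law of $T$ under $P_{\theta^0}$. The convolution of two bounded densities is continuous. In case (C), some $Q^{*k}$ therefore dominates a positive multiple of Lebesgue measure on an open ball $\mathsf B$. The same holds with $\theta^0$ replaced by any $\theta$.

**Kernels from the constraints.** Let $p$ be one of the $p_i$.

In case (C) we use Wijsman's device [17]. Take a nonzero smooth $\zeta\ge0$ with compact support in $\mathsf B$. The signed measure $e^{\theta^{0\top}t}\{p(-\partial)\zeta\}(t)\,dt$ has a bounded density $\psi$ with respect to $Q^{*k}$. Integration by parts gives
$$\mathbb E_\theta\,\psi(T_k)=p(\theta)\;e^{kA(\theta^0)-kA(\theta)}\int\zeta(t)e^{\theta^\top t}dt .$$

In case (L), write $p(\theta)=\sum_{u\in\mathcal U}c_ue^{\theta^\top u}$, with $\mathcal U\subset\mathbb Z^d$ finite. Each $u$ is a difference $t_u^+-t_u^-$ of two sums of equally many support points. With $t_0=\sum_ut_u^-$, the set $t_0+\mathcal U$ lies in the support of a single $Q^{*k}$. Let $\psi$ be the density of $\sum_uc_ue^{\theta^{0\top}(t_0+u)}\delta_{t_0+u}$ with respect to $Q^{*k}$.

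In both cases, $\psi(T_k)$ is a null kernel whose mean is $p(\theta)$ times a smooth positive function of $\theta$.

**Kernels from sufficiency.** For each $N$, let $\mathsf E$ range over a countable algebra generating the σ-field of $N$ observations. By sufficiency, $\mathsf P(\mathsf E\mid T_N)$ has a version free of $\theta$. The symmetrization of $\mathbf 1_{\mathsf E}-\mathsf P(\mathsf E\mid T_N)$ is therefore a null kernel. Let $\Psi$ be the countable family of kernels of both types.

**The orthogonal complement.** Fix $\theta\in\Theta_0$. Let $v\in L^2(P_\theta)$ have mean zero and be orthogonal to $\mathcal I_{P_\theta}(\Psi)$. We show that $v$ is a score of the null model.

Put $V=\sum_{i\le N}v(X_i)$. By (6) applied to the second type of kernel, $V-\mathbb E(V\mid T_N)$ is orthogonal to every $\mathbf 1_{\mathsf E}$, and so it vanishes. Thus for each $N$ there is a function $V_N$ such that
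$$\sum_{i\le N}v(X_i)=V_N(T_N)\quad\text{almost surely.} \tag{10}$$

In case (L), consider the map $\sum_tc_t\,t\mapsto\sum_tc_tV_1(t)$, defined on integer combinations of support points with $\sum_tc_t=0$. Separating positive and negative coefficients, (10) shows that this map is well defined. It is additive on $\mathbb Z^d$, so $v$ is an affine function of $T$.

In case (C), (10) gives $V_k(t)+V_k(t')=V_{2k}(t+t')$ for Lebesgue almost all $t,t'\in\mathsf B$. The function $V_k$ is integrable on $\mathsf B$. Applying $\nabla_t-\nabla_{t'}$ in the sense of distributions shows that its gradient is constant, so $V_k$ is affine on $\mathsf B$.

Subtract an affine function of $T$ from $v$, so that $V_k=0$ almost everywhere on $\mathsf B$. Then $V_{Nk}=0$ almost everywhere on the ball $N\mathsf B$. For almost every $x$ and every $N$, the function $V_{Nk+1}$ consequently equals $v(x)$ almost everywhere on $T(x)+N\mathsf B$. For any two such points $x$, these balls overlap when $N$ is large. So the modified $v$ is constant, and the original $v$ is again affine in $T$.

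In both cases $v=y^\top(T-\mathbb E_\theta T)$ for some vector $y$. Apply (6) to the kernel built from $p_i$. The right side of (6) is the derivative of that kernel's mean in the direction $y$. Since $p_i(\theta)=0$, it is a positive multiple of $y^\top\nabla p_i(\theta)$. So $y^\top\nabla p_i(\theta)=0$ for all $i$, which means that $y$ is tangent to $\Theta_0$.

It follows that $\mathcal I_{P_\theta}(\Psi)$ contains every mean-zero function orthogonal to the null scores. Proposition 3 now gives Proposition 4. ∎

**Proof of Proposition 5.** If $c=a/b$ with positive integers $a$ and $b$, apply Proposition 4 with $p(\theta)=\theta_2^b-\theta_1^a$. Its gradient does not vanish on the null curve.

Let $c$ be irrational, and let $\varphi$ be a similar test. Since $\varphi$ is bounded, $\beta(\theta)=\mathbb E_\theta\varphi-\alpha$ extends to an entire function on $\mathbb C^2$. We have $\beta(e^u,e^{cu})=0$ for real $u$, and hence for all complex $u$.

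Replace $u$ by $u+2\pi ij$, with $j\in\mathbb Z$. This shows that the entire function $\beta(e^u,\cdot)$ vanishes on a dense subset of a circle, and so vanishes identically. Since $u$ is arbitrary, $\beta\equiv0$. ∎
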